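\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\def\pf{\noindent{\bf Proof. }}
\def\qed{\hfill$\Box$\par\medskip}
\def\a{\alpha}\def\b{\beta}\def\g{\gamma}\def\la{\lambda}\def\s{\sigma}\def\w{\omega}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\P{\mathbb P}\def\F{\mathbb F}
\def\cZ{\mathcal Z}\def\cU{\mathcal U}\def\cO{\mathcal O}\def\cK{\mathcal K}
\def\cL{\mathcal L}\def\cS{\mathcal S}\def\cX{\mathcal X}\def\cC{\mathcal C}
\def\bt{\boldsymbol\tau}
\def\<{\langle}\def\>{\rangle}

\title{\bf A Structure Theorem for the Descendant Gromov-Witten Invariants of Symplectic Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
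\begin{document}
\maketitle

\begin{abstract}
We express all descendant Gromov-Witten invariants of a closed symplectic four-manifold with $b^+>1$, in every genus, in terms of its Seiberg-Witten invariants. The formula is a sum over sequences of basic classes, one for each covering multiplicity. Its coefficients are universal, and they are elementary for descendants of classes of degree at least two. The proof replaces the holomorphic two-form of the K\"ahler case by a localization argument based on blowups at moving points.
\end{abstract}

Taubes proved that the Seiberg-Witten invariants of a symplectic four-manifold $X$ with $b^+>1$ count embedded pseudoholomorphic curves \cite{T1,T2}. The Gromov-Witten invariants also see singular curves, branched covers and cotangent line classes, so they could contain more information. For K\"ahler surfaces with a smooth canonical divisor, Lee and Parker \cite{LP} showed that the GW invariants are sums of universal contributions from the components of that divisor. They noted, following Usher \cite{U}, that an example of McMullen and Taubes rules out the same statement for symplectic manifolds.

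This paper gives a structure theorem that holds for every symplectic four-manifold with $b^+>1$. The canonical divisor is replaced by a sequence $\g=(\g_1,\g_2,\dots)$ of basic classes, where $\g_k$ is to be covered $k$ times.

Let $t_0,t_1,\dots$ be formal elements of $H^*(X)$, and let $s_j$ be the component of $t_j$ in $H^0(X)$. The descendant invariants of non-zero classes $A$ are assembled in the series
$$
Z_X\ =\ \exp\sum_{A\ne0}\ \sum_g\ q^A\,\Big\<\exp\sum_j\tau_j(t_j)\Big\>^{\rm connected}_{g,A}.
$$
No genus variable is needed, because the dimension formula determines $g$. For $B\in H_2(X;\Z)$ let $SW(B)$ be the invariant of the canonical spin$^c$ structure twisted by $B$, with signs fixed by $SW(0)=1$. Set
$$
\epsilon_j\ =\ \frac{j!}{(-2)^j\,(2j+1)!}.
$$

\begin{theorem}[Structure Theorem]\label{main}
There are universal power series $W_k(s)$, $W_{kl}(s)$ and $S_k(t)$ such that, for every closed symplectic four-manifold $X$ with $b^+>1$,
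$$
Z_X\ =\ \sum_{\g}\ \prod_{k\ge1}\Big[SW(\g_k)\ q^{k\g_k}\ W_k(s)^{\g_k\cdot\g_k}\ \exp\int_{\g_k}S_k(t)\Big]\ \prod_{k<l}W_{kl}(s)^{\g_k\cdot\g_l}.
$$
The sum is over all sequences $\g_k\in H_2(X;\Z)$ with finitely many non-zero terms, and
$$
W_k(0)=\frac{(k!)^2}{2^{k-1}},\qquad W_{kl}(0)=\Big(\frac{k+l}{k-l}\Big)^2,\qquad S_k(t)=\sum_j\epsilon_j\,k^{2j+1}\,t_j+O(t^2).
$$
\end{theorem}

The displayed terms give every invariant that has no insertion from $H^0(X)$ or $H^1(X)$. The remaining terms of the three series are determined by the exceptional curve in the blowup of $\P^2$, so they can be computed by torus localization.

The theorem shows that every descendant invariant with a point or loop constraint vanishes. It also shows that the descendant invariants depend only on the oriented smooth manifold and its canonical spin$^c$ structure. The terms with $\g=(\g_1,0,0,\dots)$ recover $SW$, so the two sets of invariants are equivalent.

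The closest earlier results for general symplectic manifolds concern invariants without descendants. Ionel and Parker \cite{IP1} identified Taubes' invariant with a combination of GW invariants, and Usher \cite{U} proved vanishing results for certain counts of nodal curves. In the K\"ahler case, Kiem and Li \cite{KL} made the localization of \cite{LP} algebraic and proved the degree one and two formulas conjectured in \cite{MP}. Gunningham \cite{Gu} evaluated the signed counts of \'etale covers that appear in \cite{LP}. Giacchetto, Kramer, Lewa\'nski and Sauvaget \cite{GKLS} computed the invariants of an exceptional curve. We use these last two results to fix constants.

The shape of the theorem is modeled on the structure theorem for Donaldson invariants \cite{KM}, and on the products of SW invariants that arise from nested curves in sheaf counting \cite{GT,KT}. The proof borrows the blowup correspondence of Hu, Li and Ruan \cite{HLR}, the spaces of iterated blowups used to count nodal curves \cite{KP,Liu}, and the wall-crossing arguments of \cite{T2,IP3}.

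There are three steps. Sections 2--4 show that the GW series is a sum of exponentials indexed by sequences $\g$, and that the term indexed by $\g$ is supported on the cycles $\sum kD_k$ with $[D_k]=\g_k$. Sections 5 and 6 show that this term can be non-zero only if it is non-zero with exactly as many constraints as are needed to make the $D_k$ rigid and embedded. This uses a family of {\em smooth} symplectic surfaces that sweeps out $X$. Sections 7 and 8 evaluate the resulting finite count. The hypothesis $b^+>1$ enters only in Section 8, and Section 9 gives examples.

We take virtual classes and the sum formula from the literature, in the form stated in Section~1. We do not treat pairings with non-tautological classes on $\overline{\mathcal M}_{g,n}$.

\section{Gromov-Witten invariants and cycles}

Cohomology means \v Cech cohomology with complex coefficients, and classes are identified with their Poincar\'e duals. We write $K$ for the canonical class and $d(B)=\frac12(B\cdot B-K\cdot B)$. From now on domains may be disconnected, but no connected component may be mapped to a point. Thus $Z_X=\sum_Aq^AZ_A$ with $Z_A=\<\exp\sum\tau_j(t_j)\>_A$.

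Let $\cU$ be a smooth family of four-manifolds, not necessarily compact, with tame almost complex structures $J$. A {\em cycle} is a finite sum $\sum m_cC_c$, with $m_c>0$, of closed irreducible $J$-holomorphic curves in one fiber. Fix a class $A$, and let $\cZ_n$ be the space of cycles in the class $A$, topologized as currents, together with $n$ points on their support.

The space $\cZ_0$ is locally compact. Its compact subsets have finite dimension, because they are countable unions of compact pieces of moduli spaces of simple curves, and the Zariski tangent spaces of those are bounded in terms of genus and degree. The fibers of $\cZ_n\to\cZ_0$ have dimension $2n$.

The space of stable maps of each genus maps properly to $\cZ_n$. An {\em insertion} is a class $\xi\in H^*_c(\cZ_n)$ together with a power of $\psi$ at each marked point, or a sum of these. Its integral over the virtual class is written $\<\xi\>$. Multiplying by $\tau_j(\b)$ adds a marked point carrying $\psi^j{\rm ev}^*\b$. We use two properties of virtual classes.
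\begin{itemize}
\item[(V1)] The virtual class is compatible with restriction to open subsets of the moduli space, with pullback of families, and with disjoint unions. It satisfies the divisor and dilaton equations, and it agrees with the algebraic class for projective targets.
\item[(V2)] For a degeneration to the normal cone of a point or a smooth divisor, in a smooth family, the virtual class is given by the sum formula in terms of relative virtual classes.
\end{itemize}
See \cite{LR,IP2,TZ,Li}, and \cite{Pa} for a treatment in families. The sum formula is often stated numerically for closed manifolds. We use it as an identity of virtual classes, paired with compactly supported classes pulled back from $\cZ_n$. By Gromov compactness and the continuity of \v Cech cohomology, an insertion extends to all structures $C^0$-close to $J$, and by (V1) the number $\<\xi\>$ does not change.

\begin{defn}
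A cycle has {\em type} $\g=(\g_1,\g_2,\dots)$ if it can be written as $\sum_kk\,D_k$, where $D_k$ is a cycle, possibly empty, with rational homology class $\g_k$. We set
$$
d(\g)=\sum_kd(\g_k),\qquad y_j(\g)=\epsilon_j\sum_kk^{2j+1}\g_k .
$$
\end{defn}
We refer to $k$ as a {\em label}. A cycle can have several types, and having type $\g$ is a closed condition. By Vandermonde's determinant the classes $y_j(\g)$ determine $\g$.

Finally, we recall the theorem of \cite{GKLS}. For a set $\la$ of positive integers let $|\la|$ be their sum, and put
\begin{equation}\label{rho}
\rho_\la\ =\ \prod_{k\in\la}\frac{2^{k-1}}{(k!)^2}\ \prod_{k<l\ {\rm in}\ \la}\Big(\frac{k-l}{k+l}\Big)^2 .
\end{equation}
If $E$ is an exceptional sphere and $\a\cdot E=1$, then
\begin{equation}\label{exc}
\Big\<\prod_i\tau_{j_i}(\a)\Big\>_{dE}\ =\ \sum_{|\la|=d}\rho_\la\ \prod_i\Big(\epsilon_{j_i}\sum_{k\in\la}k^{2j_i+1}\Big).
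\end{equation}

\section{Blowups at moving points}

To blow up a moving point $x$ in a fiber of $\cU$, first change $J$ in a small ball around $x$, smoothly in $x$, so that it is integrable near $x$. This change is as $C^0$-small as we wish. No change is needed for $x$ in a given compact subset of the region where $J$ is already integrable.

Repeating this gives a family of blowups parametrized by {\em clusters} $(x_1,\dots,x_N)$, where $x_i$ lies in the blowup at $x_1,\dots,x_{i-1}$. We call this family a {\em tower}. Let $E_i$ be the total transform of the $i$th exceptional curve. We count curves in the class $A-\sum k_iE_i$, and call $k_i$ the multiplicity of $x_i$. A cycle downstairs {\em passes through} the cluster if its total transform minus $\sum k_iE_i$ is effective.

It is convenient to discard the unmarked spheres $E_i$ that split off as connected components. We do this by multiplying the generating series by $\exp(-\sum q^{E_i})$. The resulting invariants with multiplicities $k_i$ are finite combinations of the ordinary ones with multiplicities $k_i'\ge k_i$, and conversely. Adding $\sum(k_i'-k_i)E_i$ to a cycle shows that they all live on the cycle space for $(k_i)$.

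\begin{prop}\label{blowup}
Blow up $x$ with multiplicity $k>0$. Pull back an insertion $\xi$, and multiply it by the class $E$ at a set $S_0$ of marked points. The resulting invariant is a finite sum
\begin{equation}\label{bl}
\sum_{S\supset S_0}\ \sum_{I\neq\emptyset}\ c_{S,I}(x)\ \Big\<\xi|_S\ \prod_{j\in I}\tau_j([x])\Big\>
\end{equation}
of invariants of $\cU$. Here $\xi|_S$ is obtained by placing the marked points of $S$ at $x$ and deleting them. The coefficient $c_{S,I}$ is a polynomial in the Chern classes of the fiber at $x$. It depends only on $k$, on $I$, and on the powers of $\psi$ in $S_0$ and in $S\setminus S_0$. If $S=\emptyset$ and $I=(j)$, then $j\le k-1$.

For ordinary descendant insertions the formula also holds for $k\le0$, with additional terms $I=\emptyset$ whose coefficients are the invariants of the class $-kE$ in $\F_1$.
\end{prop}

\pf Degenerate the fiber to the union along $E$ of its blowup and a copy of $\P^2$. A relative condition on $E$ is a partition whose parts $\mu$ carry classes $h^e\in H^*(E)$ with $e\in\{0,1\}$. Match such a part with $\tau_{2\mu-2+e}([x])$, and give both the degree $2\mu-1+e$. This is a bijection between relative conditions and monomials $\prod_I\tau_j([x])$.

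Apply (V2) to $\<\xi\prod_I\tau_j([x])\>$, with the new marked points in $\P^2$. In some terms a set $S\ne\emptyset$ of old marked points lies in $\P^2$, and $\xi$ is replaced by $\xi|_S$. Consider the other terms. By the dimension formula, a component in $\P^2$ of genus $g$ with $\ell$ relative points must carry a marked point. It imposes a condition whose degree is at least $g+\ell-1$ less than that of its insertions. So the relative condition has smaller degree than the monomial, or has the same degree and fewer parts, or is the matching condition. The last occurs with non-zero coefficient by \cite[Theorem 7.1]{HLR}.

This system is triangular. Solving it expresses each relative invariant as a finite sum (\ref{bl}), with $I\ne\emptyset$ except for the leading term of the empty partition. The coefficients come from $U(2)$-equivariant invariants of $\P^2$, so they are universal.

Now degenerate the blowup to the union of itself and $\F_1$, with the points of $S_0$ in $\F_1$, and substitute. The curve in $\F_1$ has degree at least $k$, so the partition is non-empty when $k>0$. Once the unmarked spheres $E$ are discarded, the dimension formula bounds this degree in terms of $k$ and $S$. When $S=\emptyset$ every component of a cap has a relative point, so neither step raises the genus. Comparing dimensions gives $j+1\le k$. \qed

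We next define classes on the space of clusters. Fix $\a\in H^2(\cU)$. For $R\subset\{1,\dots,N\}$ with least element $i_0$, set
$$
T(R)\ =\ \a(x_{i_0})\prod_{i\in R,\ i>i_0}\Big(-\sum_{j\in R,\ j<i}E_j(x_i)\Big).
$$
The {\em content} of $R$ is the multi-index $\nu$ with $\nu_k=\#\{i\in R:k_i=k\}$. Introduce variables $z_1,z_2,\dots$ with $\deg z_k=k$, and a variable $p_\nu$ for each $\nu\neq0$. We regard the $p_\nu$ as the coefficients of a series $p=\sum p_\nu z^\nu$.

For a monomial $f=p_{\nu^1}\cdots p_{\nu^r}$, let $N$ be the sum of all entries of the $\nu^i$ and put
$$
\theta_f\ =\ \frac1{N!}\sum_{k_1,\dots,k_N>0}\ \sum_{(R_1,\dots,R_r)}T(R_1)\cdots T(R_r).
$$
The inner sum is over ordered partitions of $\{1,\dots,N\}$ in which $R_i$ has content $\nu^i$. Extend linearly to polynomials $f$ that are homogeneous under rescaling of each $z_k$. Thus $\theta_f$ is a class of degree $2N$ on a disjoint union of towers. In a product $\xi\theta\theta'$, the points of $\theta$ are blown up after any points belonging to $\xi$, and those of $\theta'$ are blown up last. Taking for $f$ the coefficients of $\exp p$ gives
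\begin{equation}\label{Theta}
\Theta(\a,z)\ =\ \sum_N\frac1{N!}\sum_{k_1,\dots,k_N}\ \prod_iz_{k_i}\Big(\a(x_i)-\sum_{j<i}E_j(x_i)\Big).
\end{equation}

The {\em weight} of an insertion $\xi$ with $n$ marked points and $N$ blown-up points is $\deg\xi-2n-2N$. Powers of $\psi$ are not counted. Multiplication by $\theta_f$ or by $\tau_j(\a)$ preserves weight.

When the fibers are closed, we view $\tau_j(\b)$ as differentiation with respect to $t_j$ in the direction $\b$. Let $\bt_j$ be the operator-valued cohomology class with $\int\b\,\bt_j=\tau_j(\b)$.

\begin{prop}\label{operator}
There is a universal series $\cL$ in $z,\a,c_1,c_2,t_j,\bt_j$, each term of which contains $\a$ and some $\bt_j$, with the following properties. Let $\ell_j(z,t)$ be the coefficient of $\a\bt_j$ in $\cL$.
\begin{enumerate}
\item[(a)] Inserting $\Theta(\a,z)$ transforms $Z_A$ into ${:}\exp\int\cL{:}\ Z_A$. The integral is over the fiber, and the colons mean that derivatives are placed to the right.
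\item[(b)] Let $\s_f$ be the polynomial in the $\tau_j(\a)$ obtained by evaluating $f$ at $p=\sum_j\ell_j(z,0)\tau_j(\a)$. Then $\<\xi\theta_f\>=\<\xi\s_f\>+\<\xi'\>$, where $\xi'$ is a sum of pullbacks of $\xi$ multiplied by other classes, all of higher weight than $\xi$. A term in which $e$ marked points of $\xi$ have been deleted is higher by at least $2e$.
\end{enumerate}
\end{prop}

\pf Remove the points in the order $x_N,\dots,x_1$. At the step for $x_i$, every class on a fiber power of the blowup is a sum of pullbacks multiplied by $E_i$ at distinct marked points, so Proposition~\ref{blowup} applies. After integrating over $x_i$, the new marked points are constrained to a small diagonal and carry the class that was attached to $x_i$. The weight changes by
$$
2(\#I-1)+2\,\#(S\setminus S_0)+\deg c_{S,I}\ \ge\ 0 .
$$
Equality holds when $x_i$ absorbs exactly the marked points carrying $E_i$ and is replaced by a single marked point, with a constant coefficient. To leading order each $T(R)$ therefore becomes a linear form in the $\tau_j(\a)$.

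In a general term, link $x_i$ to an earlier point $x_j$ if a factor $E_j$ occurs at $x_i$, or if a marked point coming from $x_i$ is later placed at $x_j$. The coefficient at each step depends only on the marked points absorbed there. Hence the term is a product over the linked groups.

Each group leaves a non-empty set of marked points on a small diagonal. These carry a product of Chern classes, of the classes $t_j$ that the group has absorbed, and of at least one $\a$, coming from its first point. Let $\cL$ be the sum of the contributions of a single group. The exponential formula gives (a). Its terms of weight zero are the linear forms above, which gives (b). \qed

We call $\s_f$ the {\em symbol} of $\theta_f$. The symbol $\s$ of a product of such classes is the product of their symbols, and $\s(\g)$ denotes its value at $\tau_j(\a)=\a\cdot y_j(\g)$.

\section{Covers of a sphere}

We need only a little information about the series $\ell_j$, and one example supplies it. Consider $\P^1\times\P^1$ relative to two vertical curves, and multiples of the horizontal class. Let $\a$ be the class of a vertical curve. The relative conditions form a polynomial ring $\mathcal F$ on symbols $[k,\b]$ with $k\geq 1$ and $\b\in\{1,pt\}$. The invariants with insertions $\exp\sum(s_j\tau_j(1)+u_j\tau_j(\a))$ define an operator $T(s,u)$ on $\mathcal F$. By (V2), $T(s,u)T(s,u')=T(s,u+u')$, so $T(s,u)=\exp\sum u_jT_j(s)$ for commuting operators $T_j(s)$.

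\begin{lemma}\label{tube}
The $T_j(s)$ are simultaneously triangular. The diagonal entry at $\prod_i[k_i,\b_i]$ is $\sum_iy_{k_i,j}(s)$, for series $y_{k,j}$ satisfying
$$
y_{k,j}(0)=\epsilon_jk^{2j+1},\qquad \frac{\partial y_{k,j}}{\partial s_1}(0)=(2j+1)\,y_{k,j}(0).
$$
\end{lemma}

\pf Each connected component of a map is constant in the vertical direction, with obstruction class $(-1)^g(\la_g-\la_{g-1}c_1(\P^1))$. Grade $[k,\b]$ by $\deg\b-1$. A component with $a$ incoming and $b$ outgoing ends raises the grading by $a+b-2$, and by $2$ more if $c_1$ is used. So the grading is preserved only by the $\la_g$ integrals with two ends, and these act diagonally.

In particular $y_{k,j}(0)$ is $(-1)^jk$ times the integral of $\la_j\psi_3^j$ over the double ramification cycle $DR_j(k,-k,0)$. By Hain's formula \cite{Ha}, $\la_jDR_j$ is homogeneous of degree $2j$ in $k$. For $k=1$ the value is $\epsilon_j$, by (V2) and the case $d=1$ of (\ref{exc}). The last formula is the dilaton equation in genus $j$ with three special points. \qed

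\begin{lemma}\label{P}
The series $P_k(z,s)=\exp\sum_j\ell_j(z,s)\,y_{k,j}(s)$ is a polynomial in $z$ of degree $k$. It is the sum of an invertible multiple of $z_k$ and a polynomial in $z_1,\dots,z_{k-1}$. The coefficient $\ell^m_j$ of $z_m$ in $\ell_j$ satisfies $\ell_{m-1}^m(0)\ne0$ and $\ell^m_j(0)=0$ for $j\ge m$.
\end{lemma}

\pf Insert $\Theta(\a,z)$ into the diagonal entry of $T(s,0)$ at $[k,pt]$. All maps have the same image, so the terms of $\cL$ of positive weight vanish and the result is $P_k$. On the other hand, (\ref{Theta}) is dual to the space of clusters along a vertical curve. Our cycle meets that curve $k$ times, so the terms with $\sum k_i>k$ vanish. Thus $\deg P_k\le k$.

The vanishing of $\ell^m_j(0)$ for $j\geq m$ is part of Proposition~\ref{blowup}. To find $\ell^m_{m-1}(0)$, use a single relative curve with the condition $[m,pt]$, and blow up one point of a vertical curve with multiplicity $m$. This gives the genus zero invariant of totally ramified degree $m$ covers of a $(-1)$-curve, which is $(-1)^{m-1}/m^2$ by \cite{BP}. On the other side of (\ref{bl}), the terms with $j<m-1$ would have negative genus. Hence $\ell^m_{m-1}(0)\neq0$.

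It follows that the coefficient of $z_m$ in $P_k(z,0)$ is an odd polynomial in $k$ of degree exactly $2m-1$. It vanishes for $k=1,\dots,m-1$, since $\deg P_k\le k$. That accounts for all of its roots, so it is non-zero at $k=m$. \qed

Thus the $P_k$ are distinct irreducible polynomials, and $P_1,\dots,P_r$ can be used as polynomial coordinates in place of $z_1,\dots,z_r$. Call a series in $z$ and other variables {\em rational} if each of its coefficients with respect to the other variables is a rational function of finitely many $z_k$.

\begin{cor}\label{unique}
Let $v_0,v_1,\dots$ be series not involving $z$.
\begin{enumerate}
\item[(a)] If $\sum_j\ell^m_j(s)v_j=0$ for all $m>r$, then $v_j=\sum_{k\le r}a_ky_{k,j}(s)$ for unique $a_k$, and hence $\sum_j\ell_jv_j=\sum_ka_k\log P_k$.
\item[(b)] If $\sum_j\ell_j(z,s)v_j$ is rational, then all $v_j$ vanish.
\end{enumerate}
\end{cor}

\pf The equations in (a) determine all $v_j$ from $v_0,\dots,v_{r-1}$, order by order in $s$. The sequences $y_{k,\bullet}$ with $k\le r$ are solutions, and their first $r$ entries form an invertible matrix. For (b), take a coefficient of lowest order in $s$. Then (a) applies with $s=0$ and some $r$, and a combination of the $\log P_k$ is rational only if it is zero. \qed

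\section{The Localization Lemma}

Let $(U,J)$ be a tame almost complex four-manifold. We assume that $J$ is integrable on an open set $V$ that meets every curve under consideration. For closed $U$ and curves of bounded area, we take $V$ to be a thin neighborhood of a Donaldson divisor \cite{D1} of large area. Then no such curve lies in $\overline V$, so the usual transversality statements hold for $J$ generic outside $V$. When $U$ is a neighborhood of a union of curves, we take $V$ to be a neighborhood of one transverse disc for each curve.

Let $\a$ be an integral class that is positive on all the curves. For a cycle $C=\sum m_cC_c$, put $w_c=\a\cdot C_c$ and
$$
Y_C\ =\ \Big\{\,\sum_cw_c\log Q_c\ :\ Q_c\in\C[z],\ \ Q_c(0)=1,\ \ \deg Q_c\le m_c\Big\}.
$$
This set is invariant under rescaling the $z_k$. It is Zariski closed, because $(Q_c)\mapsto\prod Q_c^{w_c}$ is a morphism from a product of projective spaces.

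We begin with a local model. For each $c$ take a strip $\Delta_c\times\C$, where $\Delta_c$ is a disc. On it let $\a$ be $w_c$ times the Thom class of $\{0\}\times\C$. Then $\theta_f$ is naturally supported on clusters lying over compact subsets of the discs.

\begin{lemma}\label{strip}
Suppose that $f$ vanishes on $Y_C$. Then $\theta_f$ has a representative, with such support, that vanishes near every cluster on every analytic curve which lies in $\bigsqcup\Delta_c\times\{|v|\le1\}$ and has degree $m_c$ over each $\Delta_c$.
\end{lemma}

\pf Let $G$ be the set of clusters through which the curve $\bigsqcup\{v^{m_c}=0\}$ passes. It suffices to show that $\theta_f$ vanishes in $H^{2N}_c(G)$. Indeed, it then has a representative that vanishes on a neighborhood of $G$, and rescaling $v$ carries all the given curves close to $v=0$.

Each $x_i$ is confined to a curve, so $\dim_\C G\le N$. We must therefore check that $\theta_f$ integrates to zero over each $N$-dimensional component. At a generic point of such a component, each $x_i$ is a generic point either of a line $v=0$ or of the exceptional curve of an earlier point, which we call its parent. Effectivity implies that, for a point on the $c$th line, the multiplicities along any chain of its descendants, including itself, add up to at most $m_c$.

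The component is a tower of curves. In it, $x_i$ moves in the divisor given by its line, or by $E_{\rm parent}$, minus the classes $E_j$ of the earlier points on that same curve. Integrate $\prod T(R)$ one point at a time, starting from the last, and let $i\in R$. Write $b$ for the number of earlier members of $R$ on the same curve as $x_i$.
\begin{itemize}
\item If $x_i$ lies on the $c$th line, its factor is $w_c$ when $i=\min R$, and $-b$ otherwise.
\item If $x_i$ has a parent, its factor is $0$ when $i=\min R$. Otherwise it is $1-b$ if the parent is in $R$, and $-b$ if not.
\end{itemize}
So the integral vanishes unless no point has two children and each $R$ is a union of complete chains on one line. If $R$ consists of $e$ chains on the $c$th line, it contributes $w_c(-1)^{e-1}(e-1)!$.

Now attach a variable $\eta$ to each chain. Let $Q_c=1+\sum\eta\,z^{\nu}$, summed over the chains on the $c$th line, where $\nu$ is the content of the chain. Then $\deg Q_c\le m_c$. By the power series for the logarithm, our integral is $1/N!$ times the coefficient of $\prod\eta$ in $f(\sum w_c\log Q_c)$. This is zero. \qed

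\begin{lemma}\label{vanish}
Let $\cK$ be a compact set of cycles in $U$, and suppose that $f$ vanishes on $Y_C$ for all $C\in\cK$. Then for large $M$ the class $\theta_f^M$ vanishes on the part of the cycle space of the tower that lies over a neighborhood of $\cK$. This remains true if a fixed number of other points are blown up first. Given finitely many holomorphic discs, the class and its null-homology can be taken to be supported where no point of $\theta_f^M$ is near those discs.
\end{lemma}

\pf Fix $C\in\cK$, and choose a small holomorphic bidisc in $V$ around a generic point of each component. Every nearby cycle has degree $m_c$ in the $c$th bidisc. On a neighborhood of $C$, the class $\a$ is cohomologous to the combination of Thom classes used in Lemma~\ref{strip}. That combination may be supported in any system of thin vertical strips, one in each bidisc.

Consider a batch of consecutive factors $\theta_f$ with more members than there are points blown up before the batch. Represent its members using disjoint systems of strips. Where no earlier point lies over the strips of a given member, its points form a cluster in the strips themselves. So Lemma~\ref{strip} and a cutoff function give a representative, still supported over those strips, that vanishes on the cycles near $C$ unless some earlier point lies over them.

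Points of the other members of the batch do not lie there. The points preceding the batch are too few to occupy every system of strips. Hence the product of the batch vanishes over a neighborhood of $C$, and this neighborhood does not depend on the size of the batch.

Cover $\cK$ by finitely many such neighborhoods and use one batch for each. If each of several classes vanishes on an open set, then their product vanishes on the union. The changes of $J$ in the tower are made last, and are small enough that the cycles stay in these neighborhoods.

For the final statement choose the strips away from the given discs. Removing finitely many points from $C$ does not change $H^2_c(C)$, so the cohomology between $\a$ and the Thom classes can also be supported away from the discs. \qed

We next find the common zeros of the symbols of these classes. Let $v=(v_j)$ be a sequence of numbers with $v_0=\a\cdot A$. Suppose that $\s_f(v)=0$ for every $f$ as in Lemma~\ref{vanish}. Only finitely many sets $Y_C$ occur, so for some $C\in\cK$
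$$
\exp\sum_j\ell_j(z,0)v_j\ =\ \prod_cQ_c^{w_c}.
$$
By Corollary~\ref{unique}, $v_j=\sum a_ky_{k,j}(0)$ and the left side is $\prod P_k^{a_k}$. Since this is a polynomial, the $a_k$ are non-negative integers. Unique factorization gives $Q_c=\prod P_k^{n_{k,c}}$ with $\sum_kk\,n_{k,c}\le m_c$, and the condition on $v_0$ forces equality. Taking $D_k=\sum_cn_{k,c}C_c$, we conclude:
\begin{equation}\label{zeros}
v_j=\a\cdot y_j(\g)\ \text{ for all $j$, where $\g$ is a type of a cycle in }\cK .
\end{equation}

In the next statement the cycle spaces may be those of $U$ or of a tower over $U$. The type of a cycle in a tower means the type of its image in $U$. Let $\cZ_n^\g\subset\cZ_n$ be the closed subset of cycles of type $\g$.

\begin{lemma}[Localization Lemma]\label{loc}
For every insertion $\xi$ and for $t_j\in H^2(U)$, there is a finite decomposition
$$
\Big\<\xi\,\exp\sum\tau_j(t_j)\Big\>\ =\ \sum_\g\ F_\g(t)\ \exp\sum_jt_j\cdot y_j(\g),
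$$
where $F_\g$ is polynomial in any finite set of the $t_j$. The term indexed by $\g$ depends only on the restriction of $\xi$ to $H^*_c(\cZ^\g_n)$.
\end{lemma}

\pf Fix a relatively compact open set of cycles containing the support of $\xi$, and let $\cK$ be the closure of its image in the cycle space of $U$. Insertions supported in this open set vanish above some weight, because the set has finite dimension. Let $\mathfrak n\subset\C[\tau_j(\a)]$ consist of the polynomials $g$ such that, for every $e$, some power $g^L$ satisfies $\<g^L\xi'\>=0$ for all such insertions $\xi'$ of weight at least $e$. This is a radical ideal.

Let $f$ and $M$ be as in Lemma~\ref{vanish}. By Proposition~\ref{operator}b,
$$
0\ =\ \<\s_f^L\,\xi'\,\theta_f^M\>\ =\ \<\s_f^{L+M}\xi'\>+\sum_i\<\s_f^{L-i}\,\xi'_i\>,
$$
where the weight of $\xi_i'$ exceeds that of $\xi'$ by at least $\max(2,2i)$. So $i$ is bounded independently of $L$, and descending induction on the weight shows that $\s_f\in\mathfrak n$. The same induction, applied to the divisor equation, gives $\tau_0(\a)-\a\cdot A\in\mathfrak n$.

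The Nullstellensatz holds over $\C$ in countably many variables. So by (\ref{zeros}), $\mathfrak n$ contains every polynomial that vanishes at the finitely many points $\a\cdot y(\g)$, where $\g$ runs over the types in $\cK$. The classes $\a$ fill out an open cone. The decomposition follows, with only those types appearing.

Finally, a class that restricts to zero on $\cZ_n^\g$ comes from the compactly supported cohomology of the complement. For such a class we can choose $\cK$ to contain no cycle of type $\g$. \qed

We write $\<\xi\>_\g=F_\g(0)$. If $\s(\g)\ne0$, then $\<\xi\s^{-1}\>_\g$ is defined by expanding $\s^{-1}$ at $\g$. Lemma~\ref{vanish} and (\ref{zeros}), with $\a$ generic, also give the following.

\begin{cor}\label{cutoff}
If a compact set $\cK$ of cycles in the class $\sum k\g_k$ contains no cycle of type $\g$, then some product $\theta$ of classes $\theta_f$, with $\s(\g)\ne0$, vanishes over a neighborhood of $\cK$.
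\end{cor}

\section{Sweeping families}

Let $X$ be a closed symplectic four-manifold. After a small deformation we may assume that $[\w]$ is rational. Let $\cX\to B$ be a family, over a closed oriented base, whose fibers are $X$ or small blowups of $X$. Let $\cS\subset\cX$ be a smooth family of connected symplectic surfaces $\Sigma_b$ of area greater than $\w(A)$.

Choose $J$ integrable near $\Sigma_b$, with $\Sigma_b$ holomorphic. The class $\Theta([\cS],z)$ is dual to the space of clusters along the surfaces $\Sigma_b$. No cycle in the class $A$ contains $\Sigma_b$, so by positivity of intersections none passes through such a cluster with $\sum k_i>A\cdot\Sigma_b$. Therefore
\begin{equation}\label{rel}
\int_B\ {:}\exp\int_{\cX/B}\cL\,\Big|_{\a=[\cS]}{:}\ \ Z_A^{\cX}\quad\text{is a polynomial in $z$ of degree at most }A\cdot\Sigma_b .
\end{equation}

When $B$ is a point this constrains the descendants of $H^2(X)$. To reach $H^1(X)$ and $H^0(X)$ we need families that sweep out a three-cycle, or all of $X$.

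\begin{lemma}\label{loop}
For each $a\in H^1(X;\Z)$ there is such a family in $X\times S^1$ whose class is $\Sigma\pm a\,\b$, where $\Sigma\in H^2(X)$ and $\b$ generates $H^1(S^1)$.
\end{lemma}

\pf Represent $a$ by a map $h:X\to S^1\subset\C$. Let $\varphi_k$ be Donaldson's uniformly transverse, asymptotically holomorphic sections. The sections $h\varphi_k$ have the same properties and the same zero sets. By \cite[Theorem 2]{A}, for large $k$ the linear path from $\varphi_k$ to $h\varphi_k$ has an arbitrarily $C^1$-small perturbation through asymptotically holomorphic, uniformly transverse sections. Join its ends linearly to $\varphi_k$ and $h\varphi_k$. The zero sets form the required loop. \qed

A Lefschetz pencil sweeps out $X$, but it has singular fibers. We will cancel these against the singular fibers of a second family, which does not sweep.

\begin{prop}\label{sweep}
There is a class $F$ of arbitrarily large area with the following property. For all sufficiently divisible $n$ there are a closed oriented surface $B$, a family $\cX$ obtained from $X\times B$ by blowing up $\{p\}\times B$ and then a section of the exceptional divisor, and a smooth family $\cS\subset\cX$ of connected symplectic surfaces whose image in $X\times B$ has class $nF+H\b$. Here $\b$ generates $H^2(B)$ and $H\neq0$.
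\end{prop}

\pf {\em Holomorphic models.} Take a Donaldson pencil $\{F_v\}$, $v\in S^2$, of high degree, with all fibers irreducible \cite{D2,Sm}. Let $p$ be a base point. The genus $g$ of the fibers satisfies $0<F\cdot F\le4g+4$.

We first give each $F_v$ a neighborhood with a tame complex structure, varying smoothly with $v$, that is isomorphic to a neighborhood of a curve in a projective surface. Choose a general pencil of curves of bidegree $(2,g+1)$ on $\P^1\times\P^1$ through an irreducible curve with one node. Blow up all but $F\cdot F$ of its base points. A neighborhood of the nodal curve then embeds as a neighborhood of any given singular fiber in $X$. We can make the embedding match the local coordinates at the node and the base points, with derivative along the curve that is complex linear for a tame structure. The nearby fibers of the two pencils agree near the node and are $C^1$-close elsewhere, so after a small isotopy they coincide.

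Over an annulus around each critical value, deform the model to the normal cone of its smooth fiber. Over the rest of $S^2$, use a neighborhood of the zero section in the projective completion of the normal bundle. The choices involved there are holomorphic structures on $F_v$ and its normal bundle, and a tame tubular neighborhood. They form a contractible space, so they extend. Locally in $v$, the models are pulled back from projective families.

\smallskip
{\em Linear systems.} In the model for $v$, blow up $p$ to get $E'$, and then a point $x\in E'\cong\P^1$ to get $E$. An irreducible curve of positive square has a multiple that is base point free and embeds a neighborhood of the curve \cite[III.4.2]{H}. The same proof works in projective families. Fix $n_0$ large, take $m$ large, and put
$$
L\ =\ m\,(n_0F_v-2E'-E),\qquad n=mn_0 .
$$
Then $L$ is nef and big, so its divisors are connected. Near the total transform of $F_v$, its sections separate 2-jets at one point and 1-jets at two points. By a partition of unity on $S^2\times\P^1$, there is a finite-dimensional space $\Lambda$ of smooth families of holomorphic sections with this separation property for every $(v,x)$.

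Let $\varphi_0$ be the tautological section of $L$. Its divisor is supported on the total transform of $F_v$ and is everywhere non-reduced. For $\varphi$ in a small ball $\Lambda_0\subset\Lambda$, the zero set of $\varphi_0+\varphi$ is a compact holomorphic curve in our neighborhood. When smooth, it is a symplectic surface in the blowup of $X$. These curves are parametrized by $\mathcal P=S^2\times\P^1\times\Lambda_0$.

\smallskip
{\em Removing the singular curves.} Let $\mathcal I$ be the space of pairs consisting of a point of $\mathcal P$ and a singular point of its curve. Since $\Lambda$ separates jets, $\mathcal I$ is an oriented manifold of dimension $\dim\mathcal P-2$. The map $\mathcal I\to\mathcal P$ is proper, and it is an embedding off a subset of codimension two in $\mathcal I$. The part of $\mathcal I$ with $\varphi=0$ is the union of the total transforms of the $F_v$, which is connected. So all points of $\mathcal I$ with $\varphi$ small enough lie in one component.

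The intersection number of $\mathcal I$ with the factor $\P^1$ is the Euler number of the bundle of vertical 1-jets of $L$, namely $L^3+KL^2+c_2L$. This is computed on the blowup of (surface)$\,\times\,\P^1$ along the graph of $\P^1\cong E'$, using the vertical tangent bundle. The graph has normal degree $1$. Hence $E^3=-1$ and $c_2E=1$, while $E^2D=-D\cdot E'$ and $c_2D=D\cdot E'$ for a class $D$ pulled back from the surface. We get
$$
L^3+KL^2+c_2L\ =\ -5m^3+4m^2+m\ =\ -m(m-1)(5m+1)\ \ne\ 0 .
$$
So some class $a[S^2]+b[\P^1]$ with $a\ne0$ has intersection number zero with $\mathcal I$. Represent it by a surface transverse to $\mathcal I$ on which $\varphi$ is small. Cancel its intersection points in pairs by adding tubes along paths in $\mathcal I$. The resulting surface $B$ parametrizes smooth curves. A pencil sweeps out $X$ once, so $H=\pm an$. \qed

\section{An adjunction formula for GW invariants}

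Let $X$ be any closed symplectic four-manifold. Write $t_j^{(e)}$ for the part of $t_j$ in $H^e(X)$, and put $\partial_i=\partial/\partial s_i$. Applied to each coefficient in the variables outside $H^2(X)$, the Localization Lemma gives a decomposition $Z_A=\sum_\g Z_{A,\g}$.

Give the variables $t^{(3)}$ {\em order} 1, the variables $t^{(4)}$ order 2, and all others order 0. Thus the order is the codimension of the loop and point constraints. The order of the terms of $Z_A$ is bounded, because for generic $J$ no cycle meets too many generic constraints.

\begin{theorem}\label{adj}
Suppose that $Z_{A,\g}\ne0$, and let $Y$ be its part of highest order $m$.
\begin{enumerate}
\item[(a)] $m=2d(\g)$, and $Y$ remains non-zero after setting $s=t^{(1)}=t^{(2)}=0$.
\item[(b)] There are universal series $W_k,W_{kl},S_k$, with the leading terms given in Theorem~\ref{main}, such that whenever $d(\g_k)=0$ for all $k$, $Z_{A,\g}$ is a constant multiple of
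$$
\prod_kW_k(s)^{\g_k\cdot\g_k}\ \prod_{k<l}W_{kl}(s)^{\g_k\cdot\g_l}\ \exp\sum_k\int_{\g_k}S_k(t).
$$
\end{enumerate}
\end{theorem}

\pf The relations (\ref{rel}) are differential equations whose coefficients are polynomial in $t^{(2)}$, so they hold for each $Z_{A,\g}$ separately. No term of $\int\cL$ raises the order: if it contains $t^{(3)}$ or $t^{(4)}$, then it inserts a class of at least that degree. Hence $Y$ satisfies the relations obtained by keeping only the terms that preserve the order.

\smallskip
{\em Step 1: classes of degree two.} There is an $r$ such that $A-eE$ has negative area, in a blowup of fixed size, for all $e>r$. Pair the vanishing of the corresponding invariants with a class $\b$ of degree 2, 3 or 4 at the blown-up point, and take the part of highest order. This gives $\sum_j\ell^e_j(s)\tau_j(\b)Y=0$. By Corollary~\ref{unique}a,
\begin{equation}\label{D}
\tau_j(\b)Y\ =\ \sum_{k\le r}y_{k,j}(s)\,D_k(\b)Y ,
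\end{equation}
where the $D_k(\b)$ are combinations of $\tau_0(\b),\dots,\tau_{r-1}(\b)$ with coefficients depending on $s$.

For a Donaldson divisor $\Sigma$, relation (\ref{rel}) now says that $\prod P_k^{D_k(\Sigma)}Y$ is a polynomial in $z$ of bounded degree. Expand it in the coordinates $P_k-1$. Then $\binom{D_k(\Sigma)}{N}Y=0$ for large $N$, so $Y$ is a sum of eigenvectors of the $D_k(\Sigma)$. By the definition of $Z_{A,\g}$ the only eigenvalue is $\g_k\cdot\Sigma$. Donaldson divisors for forms near $\w$ span $H^2(X)$, so
\begin{equation}\label{two}
Y\ =\ Y|_{t^{(2)}=0}\ \exp\sum_{k,j}y_{k,j}(s)\ \g_k\cdot t^{(2)}_j .
\end{equation}

\smallskip
{\em Step 2: classes of degree one.} Write $\equiv$ for equality modulo rational series. Differentiating $\sum_j\ell_jy_{k,j}=\log P_k$ gives
\begin{equation}\label{parts}
\sum_j\partial_i\ell_j\ y_{k,j}\ \equiv\ -\sum_j\ell_j\ \partial_iy_{k,j}.
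\end{equation}
Apply (\ref{rel}) to the family of Lemma~\ref{loop}, and divide by $\prod P_k^{\g_k\cdot\Sigma}$. The result is
$$
\sum_j\ell_j\,\tau_j(a)Y+\sum_{i,j}\partial_i\ell_j\ \tau_j(a\,t_i^{(1)})Y\ \equiv\ 0 .
$$
By (\ref{two}), (\ref{parts}) and Corollary~\ref{unique}b,
\begin{equation}\label{one}
\tau_j(a)Y\ =\ \Big(\sum_{i,k}\partial_iy_{k,j}\int_{\g_k}a\,t_i^{(1)}\Big)Y .
\end{equation}
So $Y$ is determined by its value at $t^{(1)}=0$. We set $t^{(1)}=0$ until the last step.

\smallskip
{\em Step 3: the unit class.} Use the family of Proposition~\ref{sweep}, and remove its two blowups by Proposition~\ref{blowup}. Every correction term, and every term with an insertion supported on the exceptional curves, contains a point insertion. Such a term absorbs only classes of degree zero, so it lowers the order. We may therefore compute as if $\cX=X\times B$ and $\a=nF+H\b$.

Take the coefficient of $\b$ in (\ref{rel}). The terms of $\cL$ linear in $\a$ contribute $H\mathcal D$, where
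$$
\mathcal D\ =\ \sum_j\ell_j\,\partial_j\ +\ \sum_{i,j}\partial_i\ell_j\ \tau_j(t_i^+)\ +\ Q_\g(z,s),\qquad t^+=t^{(2)}+t^{(3)}+t^{(4)} .
$$
Here $Q_\g$ comes from the terms $c_1\bt_j$ and $\bt_i\bt_j$. Only their parts that insert classes of degree two preserve the order. So by (\ref{two}), $Q_\g$ is a linear combination of the numbers
\begin{equation}\label{numbers}
K\cdot\g_k,\qquad \g_k\cdot\g_l\quad(k\le l)
\end{equation}
with universal coefficients.

There are two other contributions. One comes from the terms $\a^2\bt_j$. The other arises because, under normal ordering, the shift of $t^{(2)}$ along $nF$ acts after $\partial_j$ has been applied to the exponent in (\ref{two}). Both have the form $Hn\sum_k(F\cdot\g_k)\,q_k(z,s)\,Y$ with universal $q_k$. Dividing by $H\prod P_k^{nF\cdot\g_k}$ and comparing two values of $n$ eliminates them. Hence $\mathcal DY\equiv0$. By (\ref{D}) and (\ref{parts}) this reads
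\begin{equation}\label{zero0}
\sum_j\ell_j\Big(\partial_jY-\sum_{i,k}\partial_iy_{k,j}\,D_k(t_i^+)Y\Big)+Q_\g Y\ \equiv\ 0 .
\end{equation}

\smallskip
{\em Step 4: three examples.} In $\F_1$ take the type with $\g_k=E$, and the type with $\g_k=\g_l=E$. In $\P^1\times\P^1$ take the type in which $\g_k$ is a ruling. All other terms of $\g$ are zero. As $k$ and $l$ vary, the vectors (\ref{numbers}) of these types span all possible vectors.

In each example $Y|_{s=0}\neq0$ and $m=2d(\g)$. For the first two this is (\ref{exc}), together with the fact that $E$ misses a generic point. In the third, $m\le2$ by the Localization Lemma, since a ruling cannot contain two generic points. Blowing up a point with multiplicity $k$ turns the ruling into an exceptional sphere. So (\ref{exc}) and Proposition~\ref{blowup} produce a non-zero invariant of type $\g$ with a point constraint.

Applying (\ref{zero0}) to these examples, we find that $Q_\g\equiv-\sum_j\ell_j\,\kappa_j(\g,s)$ for some series $\kappa_j$. These are unique by Corollary~\ref{unique}b. By linearity the same holds for all $\g$, with $\kappa_j$ linear in (\ref{numbers}). Returning to $X$, Corollary~\ref{unique}b gives
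\begin{equation}\label{zero}
\partial_jY\ =\ \kappa_j(\g,s)\,Y+\sum_{i,k}\partial_iy_{k,j}\,D_k(t_i^+)Y .
\end{equation}
Together with (\ref{two}) and (\ref{one}), this proves the non-vanishing statement in (a). Comparing (\ref{zero}) with (\ref{two}) in the first example shows that $\partial_iy_{k,j}=\partial_jy_{k,i}$.

\smallskip
{\em Step 5: the dilaton equation.} At $s=0$, this symmetry and Lemma~\ref{tube} turn the case $j=1$ of (\ref{zero}) into
$$
\partial_1Y\ =\ \kappa_1(\g,0)\,Y+\sum_i(2i+1)\,\tau_i(t_i^+)Y .
$$
By the dilaton equation, $\partial_1$ multiplies an invariant by $2g-2+n$. The dimension formula then gives the same identity with $2K\cdot A+m$ in place of $\kappa_1(\g,0)$. Since $A=\sum k\g_k$, it follows that $m$ is a universal linear function of (\ref{numbers}). It agrees with $2d(\g)$ on the examples, and therefore always. This proves (a).

For (b), define $S_k$ by $\partial_jS_k=y_{k,j}$ and $S_k(0)=0$. Now $m=0$, so $Y=Z_{A,\g}$. Equations (\ref{two}) and (\ref{one}) show that $Y$ is $\exp\sum\int_{\g_k}S_k(t)$ times a function of $s$. By (\ref{zero}), the logarithmic derivative of that function is linear in (\ref{numbers}). When $K\cdot\g_k=\g_k\cdot\g_k$ for all $k$, the vector (\ref{numbers}) lies in the span of the first two examples. Define $W_k^{-1}$ and $(W_kW_lW_{kl})^{-1}$ to be the functions of $s$ in those examples. Their constant terms are given by (\ref{exc}). \qed

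\section{Local contributions}

Theorem~\ref{adj} reduces us to insertions $[\Gamma]$, where $\Gamma$ is a collection of points and loops of total order $2d(\g)$. Each constrains one marked point, which may also carry a power of $\psi$. This section attaches a number to each rigid cycle of type $\g$ that meets $\Gamma$.

\begin{defn}\label{config}
A {\em configuration} is a finite set of distinct, connected, embedded $J$-holomorphic curves $C_i$, each with a non-zero vector of multiplicities $n_{k,i}\ge0$, such that:
\begin{enumerate}
\item[(i)] curves that share a label $k$ are disjoint;
\item[(ii)] $n_{k,i}\le1$ unless $C_i$ is a torus of square zero;
\item[(iii)] $\Gamma$ is divided among the curves so that $C_i$ meets constraints of order $2d(C_i)$, and a curve with constraints has exactly one label;
\item[(iv)] each constrained curve is nondegenerate, and so are the unbranched covers, of the relevant degrees, of the tori of square zero.
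\end{enumerate}
Its cycle is $\sum k\,n_{k,i}C_i$, and its type is given by $\g_k=\sum_in_{k,i}[C_i]$.
\end{defn}
By the implicit function theorem, the nearby cycles of this type form a space of dimension $2d(\g)$, and only the given one meets $\Gamma$. It is usually not isolated among all cycles that meet $\Gamma$. We get around this as follows.

Let $\cO$ be a relatively compact open set of cycles in $U$, such that no cycle of type $\g$ on its boundary meets $\Gamma$. A {\em cutoff} is a pair $(\theta,\xi)$. Here $\theta$ is a product of classes $\theta_f$ with $\s(\g)\ne0$, and $\xi$ is an insertion on the tower, compactly supported over $\cO$, whose restriction to the cycles of type $\g$ is $[\Gamma]\theta$. Cutoffs exist by Corollary~\ref{cutoff}, applied to the cycles of $\partial\cO$ that meet $\Gamma$. A cutoff for $J$ extends to all nearby structures, and the number $\<\xi\s^{-1}\>_\g$ is the same for all of them.

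\begin{prop}\label{sum}
There is a number $w(\cC)$ for each configuration $\cC$, depending only on its germ, with the following property. Suppose that there are finitely many ways of writing a cycle in $\cO$ that meets $\Gamma$ as a cycle of type $\g$, and that all of them are configurations. Then for every cutoff
$$
\<\xi\,\s^{-1}\>_\g\ =\ \sum_\cC w(\cC).
$$
The number $w$ is constant along paths of configurations and multiplicative for disjoint unions.
\end{prop}

\pf By the Localization Lemma, the left side does not depend on $\xi$ once $\theta$ is given.

We claim that it is also unchanged when $(\theta,\xi)$ is replaced by $(\theta\theta',\xi\theta')$. By Proposition~\ref{operator}b, the difference consists of pullbacks of $\xi$ multiplied by other classes, with total weight greater than $2d(\g)$. Restrict one of these to the cycles of type $\g$. There $\xi=[\Gamma]\theta$, and we can represent $\theta$ by a class supported on clusters in $V$, where $J$ has not been changed. The restriction thus comes from an open set of dimension at most $2d(\g)+2N+2n$. Its degree is larger than this, so it vanishes, and the Localization Lemma proves the claim.

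Now take $U$ to be a regular neighborhood of one configuration, and $\cO$ small. The curves form a basis of $H_2(U)$, so the type determines the multiplicities. Let $(\theta',\xi')$ be any cutoff. Represent $\theta'$ by a class supported near some discs transverse to the curves. By the last statement of Lemma~\ref{vanish}, there is a cutoff $(\theta,\xi)$ supported away from those discs. The class $\xi\theta'$ lives where the two sets of points are far apart, and there the order of the blowups is irrelevant. It is therefore a cutoff for both $\theta\theta'$ and $\theta'\theta$. By the claim, $\theta$ and $\theta'$ give the same number. This defines $w(\cC)$.

In general, use Corollary~\ref{cutoff} to enlarge $\theta$ until there are classes $\xi_C$ that are cutoffs in small neighborhoods of the finitely many cycles $C$. Then $\xi-\sum\xi_C$ vanishes on the cycles of type $\g$. Decomposing each $\<\xi_C\s^{-1}\>_\g$ according to the types in a regular neighborhood of $C$ gives the formula. The last statement follows by extending cutoffs and by taking their products. \qed

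A small perturbation makes the curves of a configuration meet in transverse double points. We can deform $J$ along one curve while leaving it fixed near finitely many points. Call two nondegenerate constrained curves equivalent if their germs are joined by a path of nondegenerate ones, and call the equivalence classes {\em chambers}. Then $w$ depends only on the chambers of the curves, their multiplicities, and their intersection numbers.

An unconstrained curve of genus $h$ is {\em standard} if it is equivalent to the zero section of a generic holomorphic line bundle of degree $h-1$. Any nondegenerate unconstrained curve with a complex linear normal operator is standard, since degeneracy then has real codimension two. We now evaluate $w$ on standard curves.

A sphere with a set $\la$ of labels is exceptional. Its cycle is isolated, so we can take $\theta=1$, and (\ref{exc}) gives $w=\rho_\la$.

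\begin{lemma}\label{torus}
A standard torus has $w=1$ for all multiplicities.
\end{lemma}

\pf Let $N$ be a non-torsion line bundle of degree zero on an elliptic curve $T$. In the projective completion of $N$, the cycles in the classes $d[T]$ are supported on two disjoint standard tori. This surface is deformation equivalent to $T\times\P^1$. Degenerating $T$ to a nodal curve expresses its series as a trace on $\mathcal F$. By Lemma~\ref{tube} that trace is
$$
\prod_k\Big(1-q^k\exp\sum_ju_j\,y_{k,j}(0)\Big)^{-2}.
$$
Each torus contributes the square root, all of whose coefficients are 1. \qed

The next lemma separates labels. Let $U$ be a complex surface containing a union of labeled curves, and let $D$ be a holomorphic disc through a point $x$. Suppose that the curves meeting $D$ do so only at $x$, and are transverse there to $D$ and to each other. Suppose that they carry a set $\la$ of distinct labels, each with multiplicity one. Suppose also that the normal bundle of each has $H^1=0$ and has a single section, which is non-zero at $x$. Let the remaining curves be standard. There are two ways to obtain a configuration:
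\begin{itemize}
\item[$\cC_a$:] blow up $x$ and take proper transforms;
\item[$\cC_b$:] for each $k\in\la$, blow up a separate point $x_k\in D$ near $x$, and give the label $k$ to the proper transform of the deformation of its curve through $x_k$.
\end{itemize}

\begin{lemma}\label{split}
$\displaystyle w(\cC_a)\ =\ w(\cC_b)\prod_{k<l\ {\rm in}\ \la}W_{kl}(0)^{-1}$.
\end{lemma}

\pf Let $\g$ be the type in $U$. Choose a small neighborhood $\cO$ of the cycle, and then a small closed disc $\delta\subset D$ around $x$, so that no cycle of type $\g$ in $\partial\cO$ meets $D$ only within $\delta$. Lemma~\ref{vanish} and Corollary~\ref{cutoff} give a cutoff $(\theta,\xi)$ on the space of cycles that meet $D$ only within $\delta$, with its points supported away from $D$.

A cycle with multiplicity $|\la|$ at $x$, or with multiplicity $k$ at each $x_k$, has no other intersection with $D$. So $\xi$ pulls back to a cutoff on both blowups. The only cycles of type $\g$ there are $\cC_a$ and $\cC_b$; in the second case each $x_k$ must receive exactly one label, and that label must be $k$.

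Thus both numbers are invariants $\<\xi g\>$ of the blowups. Here $g$ is any polynomial in the descendants of $H^2(U)$ that agrees with $\s^{-1}$ to high order at $\g$ and vanishes to high order at the other types.

Degenerate $U$ to the normal cone of $D$, and move the blown-up points onto the new component $\P^1\times D$. The curves in that component are pinned by those points. So it contributes vectors $b_a$ and $b_b$, depending only on $\la$, in the span $\mathcal V\subset\mathcal F$ of the conditions $\prod[\mu_i,pt]$ with $\sum\mu_i=|\la|$. The relative invariants of $(U,D)$ with insertion $\xi g$ give a linear functional $v_g$ on $\mathcal V$. By (V2),
$$
w(\cC_a)=v_g(b_a),\qquad w(\cC_b)=v_g(b_b),\qquad v_{g\,\tau_j(D)}=v_g\circ T_j(0).
$$

By Lemma~\ref{tube}, the joint eigenvalues of the $T_j(0)$ on $\mathcal V$ are distinct, and they are indexed by the partitions of $|\la|$. The one indexed by $\la$ is $D\cdot y_j(\g)$. Multiply $g$ by a polynomial in the $\tau_j(D)$ that equals 1 to high order at this eigenvalue and vanishes at the others. Then $v_g$ is a multiple of a fixed eigenvector $e_\la$. Hence
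$$
\big(w(\cC_a),\,w(\cC_b)\big)\ =\ c\,\big(e_\la(b_a),\,e_\la(b_b)\big),
$$
where only the scalar $c$ depends on $U$. When $U$ is a neighborhood of a single sphere of square zero, the left side is $(\rho_\la,\prod_{k\in\la}\rho_{\{k\}})$. Both entries are non-zero, and their ratio is given by (\ref{rho}). \qed

Let $w_k(h)$ be the value of $w$ on a standard curve of genus $h$ with the single label $k$ and multiplicity one.

\begin{cor}\label{standard}
Suppose that a configuration consists of standard curves, and that its tori are disjoint from all its other curves. Then
$$
w\ =\ \prod_{k,i}w_k(h_i)^{n_{k,i}}\ \prod_{k<l}W_{kl}(0)^{\g_k\cdot\g_l},
$$
where $h_i$ is the genus of $C_i$.
\end{cor}

\pf The tori contribute 1 by Lemma~\ref{torus}. Model the other curves by a holomorphic plumbing, in which we are free to raise the degree of a normal bundle by one before blowing up. Applied to a single curve $C$, Lemma~\ref{split} replaces it by one curve for each of its labels. Any two of these meet in $C\cdot C+1$ points, and we gain a factor $W_{kl}(0)^{-1}$ for each pair. Applied at a crossing of two curves with labels $k$ and $l$, the lemma shows that the crossing contributes a factor $W_{kl}(0)$. After all crossings are removed, the curves are disjoint. \qed

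\section{Proof of the Structure Theorem}

Assume first that $X$ is minimal, and fix $A$. Choose $J$ generic for all curves of area at most $\max(\w(A),\w(K))$. Then every irreducible curve $C$ in this range has $d(C)\ge0$ and $C\cdot C\ge0$, so any two cycles have non-negative intersection number. Such a curve moves in a family of dimension at most $2d(C)$, with equality only if it is embedded. For $D_k=\sum_in_{k,i}C_i$ we have
$$
d(D_k)\ =\ \sum_in_{k,i}\,d(C_i)+\sum_i\binom{n_{k,i}}2C_i\cdot C_i+\sum_{i<i'}n_{k,i}\,n_{k,i'}\,C_i\cdot C_{i'} .
$$
If $\sum kD_k$ meets a generic $\Gamma$ of order $2d(\g)$, then $\sum_kd(D_k)\le\sum_id(C_i)$. This forces the conditions of Definition~\ref{config}. So Proposition~\ref{sum}, with $\theta=1$, gives
\begin{equation}\label{count}
\<[\Gamma]\>_{A,\g}\ =\ \sum_\cC w(\cC).
\end{equation}

We rewrite this sum using wall-crossing. Form the polynomial ring on symbols $[C,n]$, where $C$ stands for a chamber, a homology class and a subset of $\Gamma$, and $n$ is an allowed vector of multiplicities. A monomial either describes a configuration, with intersection numbers given by the homology classes, or violates (i) or (iii). In the second case set $w=0$. Put
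$$
e_C=1+\sum_n[C,n],
$$
and discard monomials of area greater than $\w(A)$. Then (\ref{count}) is the value of $w$ on the part of $\prod_Ce_C$ with class $A$, type $\g$ and constraints $\Gamma$. The product is over the embedded curves of $(X,J)$ that are made rigid by a subset of $\Gamma$.

Taubes' invariant $Gr$ is given by the same product, using only the label 1 and replacing $w$ by the product of his weights. The weight of a curve that is not a torus of square zero is its sign. The weights of a standard torus all equal 1. We use the following two results of Taubes.
\begin{itemize}
\item $Gr=SW$, including the invariants with loop constraints \cite{T1}. By charge conjugation, if $Gr(B)\ne0$ then both $B$ and $K-B$ are represented by cycles.
\item Along a generic path of structures, a curve changes chamber only at two kinds of walls (\cite[Section 5]{T2}; see also \cite{IP1,IP3}). At the first the local equation is $x^2=b$. Nearby structures then have either no curve, or two curves $C_\pm$ of opposite signs, one in each adjacent chamber. At the second, a torus $C$ of square zero becomes a torus $C'$, and a torus $C''$ in the class $2[C]$ is created. His count of the curves near the wall is the same on both sides.
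\end{itemize}

Any two germs of the same topological type are joined by such a path, and we can carry the other curves of a configuration along unchanged. At a wall, choose one cutoff and apply Proposition~\ref{sum} on the two sides. This shows that $w$ vanishes on the ideal generated by the homogeneous parts of
$$
e_{C_+}e_{C_-}-1\qquad\text{and}\qquad e_C-e_{C'}e_{C''} .
$$
The same is true of Taubes' weights.

For each class $B$ and subset $S\subset\Gamma$ of order $2d(B)$, let $e_{B,S}$ denote the standard curve if $S=\emptyset$, and a fixed positive chamber otherwise. By descending induction on area, we have modulo this ideal
\begin{equation}\label{prod}
\prod_Ce_C\ =\ \prod_{B,S}e_{B,S}^{\ n_{B,S}},\qquad n_{B,S}\in\Z .
\end{equation}

\begin{lemma}\label{basic}
If $n_{B,S}\neq0$, then $S=\emptyset$ and $B\cdot T=0$ for every $J$-holomorphic torus $T$ of square zero.
\end{lemma}

\pf Let $(B,S)$ be a counterexample of least area. Then $Gr(B)$, with constraints $S$, equals $n_{B,S}$. Indeed, any other contribution from (\ref{prod}) would involve a counterexample of smaller area. So $B$ and $K-B$ are represented by cycles. This gives $-2d(B)=B\cdot(K-B)\ge0$, so $S=\emptyset$. It also gives $B\cdot T\ge0$ and $(K-B)\cdot T\ge0$. Since $K\cdot T=0$, we get $B\cdot T=0$, a contradiction. \qed

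Hence (\ref{count}) vanishes when $d(\g)>0$. By Theorem~\ref{adj}a, $Z_{A,\g}=0$ unless $d(\g)=0$. When $d(\g)=0$, Lemma~\ref{basic} shows that Corollary~\ref{standard} applies to every configuration occurring on the right of (\ref{prod}). It remains to find $w_k(h)$.

\begin{lemma}\label{genus}
$w_k(h)=W_k(0)^{h-1}$.
\end{lemma}

\pf We know this for $h=0$ and $h=1$. For $h\ge2$, take a minimal surface of general type with $K^2=h-1$ and a smooth canonical curve. A hypersurface of degree 10 in $\P(1,1,2,5)$ and the surfaces of \cite{Ho} provide all values of $K^2$. Its only basic classes are $0$ and $K$, with $SW(K)=(-1)^\chi$, where $\chi$ is the holomorphic Euler characteristic. So (\ref{prod}) is $e_K^{\pm1}$, and the invariant of $dK$ without insertions is
$$
\sum_{|\la|=d}(-1)^{\chi\,\#\la}\ \prod_{k\in\la}w_k(h)\prod_{k<l\ {\rm in}\ \la}W_{kl}(0)^{h-1}.
$$
By \cite[Sections 7 and 9]{LP}, this invariant is the count of degree $d$ \'etale covers of a spin curve of genus $h$ and parity $\chi$, each signed by its own parity. By \cite{Gu} that count is
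$$
\sum_{|\la|=d}(-1)^{\chi\,\#\la}\,\rho_\la^{\,1-h}.
$$
The lemma follows by induction on $d$. \qed

An unconstrained curve has $C\cdot C=h-1$. So $w$ takes the same value
$$
\prod_kW_k(0)^{\g_k\cdot\g_k}\prod_{k<l}W_{kl}(0)^{\g_k\cdot\g_l}
$$
on all the configurations of type $\g$ on the right of (\ref{prod}). Condition (i) of Definition~\ref{config} concerns one label at a time, and $e_{B,\emptyset}$ factors over the labels once its symbols are set equal to 1. Hence, for each integral lift of $\g$ with $\sum k\g_k=A$, the signed number of these configurations is $\prod_kGr(\g_k)=\prod_kSW(\g_k)$.

This computes $Z_{A,\g}$ at $t=0$. If that value is zero, then $Z_{A,\g}=0$ by Theorem~\ref{adj}a. Otherwise every $d(\g_k)$ vanishes, and Theorem~\ref{adj}b gives the dependence on $t$. This proves Theorem~\ref{main} for minimal $X$.

\medskip

Finally, suppose that the theorem holds for $X$, and let $\tilde X$ be its blowup. All invariants of $X$ with a point insertion vanish, so only the terms with $I=\emptyset$ survive in Proposition~\ref{blowup}. Thus $Z_{\tilde X}$ is the product of $Z_X$ and the series of the classes $dE$ in $\F_1$. By (\ref{exc}) and Theorem~\ref{adj}b, the second factor is the sum in Theorem~\ref{main} taken over $\g_k\in\{0,E\}$, with all coefficients $SW$ equal to 1. Since $X$ has simple type, $SW(B+eE)$ equals $SW(B)$ for $e=0,1$ and vanishes otherwise. So the theorem holds for $\tilde X$. Every symplectic four-manifold is deformation equivalent to an iterated blowup of a minimal one, and the proof is complete. \qed

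\section{Examples and consequences}

In the examples we take $t_j\in H^2(X)$ and write $y_k(B)=\sum_j\epsilon_jk^{2j+1}\,t_j\cdot B$.

\medskip
\noindent{\bf Tori.} Suppose that the basic classes are pairwise orthogonal and have square zero. Then the sum factors:
$$
Z_X\ =\ \prod_{k\ge1}\ \sum_BSW(B)\ q^{kB}\,e^{y_k(B)} .
$$
This covers the minimal elliptic surfaces, the manifolds obtained from them by fibered knot surgery, and the example of McMullen and Taubes. A regular fiber in the canonical divisor contributes $1-q$ to the SW series, and a fiber of multiplicity two contributes $1+q$. At $t=0$, the logarithms of $\prod(1-q^k)$ and $\prod(1+q^k)$ are the two series found in \cite[Section 10]{LP}.

\medskip
\noindent{\bf One basic class.} Suppose that the only basic classes are $0$ and $K\neq0$. Then $\g$ is described by a set $\la$ of labels, and
$$
Z_X\ =\ \sum_\la\ SW(K)^{\#\la}\ \rho_\la^{\,-K\cdot K}\ q^{|\la|K}\ \prod_{k\in\la}e^{y_k(K)} .
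$$
This holds whether or not $X$ is K\"ahler.

\medskip
\noindent{\bf Products with a sphere.} Hirschi and Wang \cite{HW} used GW invariants to obstruct deformation equivalences between products $X\times S^2$, in connection with Donaldson's four-six question. Theorem~\ref{main} shows how far such obstructions can go.

\begin{cor}
Let $b^+(X)>1$. The pairings of the classes $GW_{g,n}(X,A)\in H_*(\overline{\mathcal M}_{g,n}\times X^n)$ with tautological classes are determined by the cohomology ring, the canonical class and the SW invariants of $X$. The same holds for $X\times S^2$.
\end{cor}

\pf By the splitting axioms, the descendant invariants determine all tautological pairings \cite{FP}. For $A=0$ these depend only on the cohomology ring and the Chern classes, and for $A\ne0$ they are given by Theorem~\ref{main}. The GW classes of $S^2$ are tautological \cite{FP}, so the second statement follows from the product formula \cite{HS}. \qed

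\end{document}
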